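\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\calL}{\mathcal L}
\newcommand{\calB}{\mathcal B}
\newcommand{\calS}{\mathcal S}
\newcommand{\calY}{\mathcal Y}
\newcommand{\calK}{\mathcal K}
\newcommand{\bj}{{\mathbf j}}

\title{The Landau equation for a quantum particle\\ in a random Coulomb field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the linear Landau equation, with its Coulomb logarithm, from the Schr\"odinger equation for a fast particle in a three-dimensional Poisson gas of smooth, unscreened charges. The Hamiltonian is time independent and contains no small parameter. The limit holds for all kinetic times and for general pure initial states, and the Wigner transform is self-averaging when the initial position density has no atoms. The Coulomb field is the borderline medium at which the collision operator of radiative transfer with long-range interactions diverges. The proof uses neither mixing nor an expansion in the number of collisions. It rests on the fact that a long-range medium records the path of the particle, which excludes interference between different paths.
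\end{abstract}

\section{Introduction}

We study a quantum particle moving among randomly placed, fixed electric charges. Its wave function solves
\begin{equation}\label{schro}
\left\{
\begin{array}{l}
\displaystyle i\partial_t\psi=-\tfrac12\Delta\psi+\mathsf V\psi,\qquad (t,x)\in\R_+\times\R^3,\\[2mm]
\displaystyle \mathsf V(x)=\int_{\R^3}\big(\phi(x-y)-\phi(y)\big)\,(\mathsf n(dy)-dy),\qquad \phi=\varrho*\frac1{|x|}.
\end{array}\right.
\end{equation}
Here $\mathsf n$ is a Poisson point process of unit intensity, and $dy$ is a neutralizing background. The profile $\varrho\in C_c^\infty(\R^3)$ of a charge is real and radial, with $Z=\int\varrho\neq0$. Thus $\phi(x)=Z/|x|$ outside a ball. Subtracting $\phi(y)$ only fixes the origin of energies, and makes the integral converge in mean square. We show that a particle of large momentum $\lambda v$, observed over distances of order $\lambda^4/\log\lambda$, is described by the linear Landau equation
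\begin{equation}\label{landau}
\partial_tf+v\cdot\nabla_xf=\calL f,\qquad
\calL=\nabla_v\cdot D(v)\nabla_v,\qquad
D(v)=\frac{8\pi Z^2}{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big).
\end{equation}
Equivalently, $\calL=8\pi Z^2|v|^{-3}\Delta_{\mathbb S^2}$.

The question comes from the theory of waves in random media with slowly decaying correlations. Gomez, Pinaud and Ryzhik \cite{GPR} analyze the radiative transfer equations that are expected in such media. In three dimensions, a power spectrum behaving like $|\xi|^{-2-2\beta}$ at the origin, with $\beta\in(0,1)$, produces a collision operator of order $2\beta$ on the sphere. The potential in \eqref{schro} has the spectrum $16\pi^2\hat\varrho(\xi)^2|\xi|^{-4}$. This is the endpoint $\beta=1$, where the collision integral diverges logarithmically. Every dyadic length scale between the size of a charge and the distance travelled then contributes equally to the deflection. The resulting angular diffusion has been used to describe fast electrons in matter since the work of Williams \cite{W}.

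The derivations of kinetic equations from a time-independent Schr\"odinger or wave equation that we know of assume short-range correlations. We refer to \cite{Sp,EY,LS} for weak coupling, to \cite{EE} for low density, and to \cite{ESY,He,BDH,QD} for longer times. Long-range correlations are treated in \cite{Go} for a potential that also fluctuates in time. Diffusion of the wave vector in a static medium is obtained in \cite{BKR}, for a mixing medium and in a regime where the wave follows the classical rays. For classical particles, equation \eqref{landau} is derived in \cite{KP,DGL} under mixing or finite range assumptions. For Poisson fields with Coulomb tails it is predicted in \cite{NSV}, on the basis of estimates of the deflections and of their correlations.

These methods do not apply to \eqref{schro}. The total cross section is infinite, so one cannot count collisions. The distance travelled is a power of $\lambda$ beyond the range of geometrical optics. Finally, every charge acts on the whole history of the particle. Our proof has three ingredients.

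The first one takes advantage of the long range of the potential. A displacement of the charges that is too small to be detected statistically multiplies the amplitude of a path $Y$ by $\exp(i\int\chi(Y(t))dt)$, where $\chi$ is any prescribed test function. It follows that the occupation measure of the path is a classical variable, which can be adjoined to the Wigner measure. A path without self-intersections is determined by its occupation measure and its endpoint, so it cannot interfere with any other path. It is therefore enough to prove a lower bound near one such path at a time.

Second, near a given path we modify the dispersion relation so that the wave can never turn back, whatever the potential. A dyadic argument in time compares this guided dynamics with the true one.

Third, a charge located ahead of a guided wave affects it in a way that is smooth, and to first order harmonic, in the position of the charge. The dyadic pieces of the Coulomb potential are iterated Laplacians of compactly supported functions. An integration by parts then takes the place of mixing in a perturbed test function argument.

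Several of these ideas have precedents. Modifying the dynamics to forbid self-intersections is due to \cite{KP}, and perturbed test functions for Wigner transforms are used in \cite{BPR}. The phase $\int\chi(Y)$ appears in the correlations of waves in mismatched media studied in \cite{BR}. That records in the environment suppress interference is a familiar principle in physics, see \cite{GH}.

Section \ref{prelim} contains the scaling and the facts we need about the potential. The results are stated in Section \ref{res}: Theorem \ref{th1} is the kinetic limit and Theorem \ref{th2} the self-averaging property. They are proved in Sections \ref{pf1} and \ref{pf2}.

We stress that the smoothness of $\varrho$ is used in the proof. Point charges, for which the Coulomb logarithm should be cut off at the wavelength, are not covered.

\section{Preliminaries}\label{prelim}

\paragraph{Scaling.} Let $\lambda\to\infty$ and set
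\[
L=\frac{\lambda^4}{\log\lambda},\qquad h=\frac1{\lambda L},\qquad N=L^3,\qquad q=\frac h\lambda,\qquad \kappa=q\sqrt N=\frac1{\sqrt{\log\lambda}}.
\]
With $P=-ih\nabla$, the function $\psi_h(t,x)=L^{3/2}\psi(Lt/\lambda,Lx)$ solves
\begin{equation}\label{scaled}
ih\partial_t\psi_h=\big(\tfrac12|P|^2+V\big)\psi_h,\qquad
V(x)=q\int\big(K(x-y)-K(y)\big)(\eta(dy)-Ndy).
\end{equation}
Here $\eta$ is a Poisson process of intensity $N$, $K=\varrho_L*|x|^{-1}$ and $\varrho_L=L^3\varrho(L\,\cdot)$.

\paragraph{Notation.} The $L^2$ inner product $\langle\cdot,\cdot\rangle$ is linear in its second argument, and $\|X\|_p=(\E|X|^p)^{1/p}$. We write $\Op(a)=a^w(x,P)$ for the Weyl quantization, so that $\langle\psi,\Op(a)\psi\rangle$ is the integral of $a$ against the Wigner transform of $\psi$. A family has the Wigner measure $\mu$ if this quantity tends to $\int a\,d\mu$ for all $a\in C_c^\infty$. We use the standard semiclassical calculus \cite{Z}.

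A quantity is \emph{negligible} if all its moments are $O(\lambda^{-\infty})$. A function is \emph{of class $\Lambda$} if $|\partial^\alpha a|\le C(C\Lambda)^{|\alpha|}\alpha!^2$ for all $\alpha$. Compactly supported functions of class $1$ are dense in $C_c^\infty$. A small numerical constant $\eps>0$ will be fixed in Section \ref{step3}, and $M=\lceil1000/\eps\rceil$.

\paragraph{Poisson integrals.} Let $I_m(f)$ be the multiple Wiener--It\^o integral of a bounded, compactly supported kernel $f(y_1,\dots,y_m)$ with respect to $\eta-Ndy$. We recall three facts, see \cite{La,LP}. The product formula reads
\begin{equation}\label{prod}
I_1(\varphi)I_m(f)=I_{m+1}(f\otimes\varphi)+\sum_{i=1}^m\Big[I_m(\varphi(y_i)f)+I_{m-1}\Big(N\int\varphi(y_i)f\,dy_i\Big)\Big].
\end{equation}
We say that the $i$-th bracket is obtained by \emph{merging} $\varphi$ with $y_i$. Next, for bounded $G$ and any $i$,
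\begin{equation}\label{dual}
\E[G(\eta)I_m(f)]=N\int\E\big[(G(\eta+\delta_y)-G(\eta))\,I_{m-1}(f|_{y_i=y})\big]dy.
\end{equation}
Finally, if $f$ is supported in $E_1\times\dots\times E_m$ and $p$ is an even integer, then
\begin{equation}\label{mom}
\|I_m(f)\|_p\le(pm)^m\sup|f|\prod_{i=1}^m\max(1,N|E_i|)^{1/2}.
\end{equation}
Indeed, the diagram formula expresses $\E I_m(f)^p$ as a sum over at most $(pm)^{pm}$ partitions without singletons. Each block contributes at most the smallest of its numbers $N|E_i|$.

\paragraph{The potential.} Let $\theta$ be a real radial function of class $1$, supported in the unit ball, with $\hat\theta(\xi)=1+O(|\xi|^{2M+2})$. Put $\theta_j=2^{3j}\theta(2^j\cdot)$ and $j_*=\lfloor\log_2L\rfloor$. We write $K=\sum_{j=0}^{j_*}K_j$, where
\[
K_0=\theta*K,\qquad K_j=(\theta_j-\theta_{j-1})*K\quad(0<j<j_*),\qquad K_{j_*}=K-\theta_{j_*-1}*K.
\]
All sums over scales stop at $j_*$. For $j\ge1$ and $0\le l\le M$, the function $\hat K_j(\xi)/|\xi|^{2l}$ is entire. By the Paley--Wiener theorem and scaling,
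\begin{equation}\label{Kj}
K_j=\Delta^lK_j^{(l)},\qquad \operatorname{supp}K_j^{(l)}\subset B(0,C2^{-j}),\qquad |\partial^\alpha K_j^{(l)}|\le C_\alpha2^{j(1+|\alpha|-2l)},
\end{equation}
with $C_\alpha=C^{1+|\alpha|}\alpha!^2$ if $j<j_*$. Adding a random constant to $V$ does not change the Wigner transform. We may therefore take $V=\sum_jV_j$, with
\[
V_j(x)=I_1\big(qK_j(x-\cdot)\big)\quad(j\ge1),\qquad V_0(x)=I_1\big(qK_0(x-\cdot)-qK_0(x_*-\cdot)\big),
\]
where $x_*$ is any fixed point. Set $w_j=(N2^{-3j})^{1/2}\ge1$, and note that
\begin{equation}\label{size}
q2^jw_j=\kappa2^{-j/2},\qquad h2^j\le\lambda^{-1}.
\end{equation}
By \eqref{mom} and the embedding $W^{1,p}\subset L^\infty$ at scale $2^{-j}$, with $p$ large,
\begin{equation}\label{Vj}
\Big\|\sup_{|x|\le R}|\partial^\alpha V_j|\Big\|_p\le C_{R,\alpha,p}\,\kappa\,2^{j(|\alpha|-1/2+\eps)}.
\end{equation}
This also holds for $j=0$, because the kernel of $V_0/q$ and its derivatives are bounded in $L^2\cap L^\infty$. Since $\nabla V$ is stationary, \eqref{Vj} and the Borel--Cantelli lemma give $V(x)=O(|x|^2)$ at infinity almost surely. The Hamiltonian is thus essentially self-adjoint on $C_c^\infty$ by the Faris--Lavine theorem \cite[Theorem X.38]{RS}.

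\section{Main results}\label{res}

We use the probabilistic representation of \eqref{landau}. Let $\mu_0$ be a probability measure on $\R^3\times(\R^3\setminus\{0\})$. Let $\Q$ be the law of the $C^1$ path $Y$ such that $(Y(0),\dot Y(0))$ has law $\mu_0$ and $\dot Y$ is the diffusion with generator $\calL$. The speed $|\dot Y|$ is constant. The law $f_t$ of $(Y(t),\dot Y(t))$ is the solution of \eqref{landau} with initial condition $\mu_0$.

\paragraph{The kinetic limit.} The first theorem concerns the mean of the Wigner transform.

\begin{theorem}[Landau limit]\label{th1}
Let $\psi_h$ solve \eqref{scaled}. Suppose that the initial conditions are deterministic unit vectors of $L^2(\R^3)$ whose Wigner measure $\mu_0$ is a probability measure with $\mu_0(\{v=0\})=0$. Then, for all $t\ge0$ and $a\in C_c^\infty(\R^6)$,
\[
\lim_{\lambda\to\infty}\E\langle\psi_h(t),\Op(a)\psi_h(t)\rangle=\int a\,df_t.
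\]
\end{theorem}

No regularity of the initial conditions is needed. For instance, one may take $\psi(0,x)=e^{i\lambda v_0\cdot x}u(x)$ in \eqref{schro}, with $v_0\ne0$ and $u$ any fixed unit vector. Then $\mu_0=\delta_{(0,v_0)}$. In this case the theorem says that the direction of the momentum at time $t\lambda^3/\log\lambda$ is distributed, after averaging over the medium, according to the heat kernel on the sphere. The constant $8\pi Z^2$ is the limit of $2\pi Z^2\kappa^2\log L$, and $\log L$ is the Coulomb logarithm. Its upper cutoff is the distance travelled.

\paragraph{Self-averaging.} For initial states that are spread out in space, the Landau equation holds in a single realization of the medium.

\begin{theorem}[Self-averaging]\label{th2}
Suppose in addition that the position marginal of $\mu_0$ has no atoms. Then, for all $t\ge0$ and $a\in C_c^\infty(\R^6)$,
\[
\lim_{\lambda\to\infty}\E\Big|\langle\psi_h(t),\Op(a)\psi_h(t)\rangle-\int a\,df_t\Big|^2=0.
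\]
\end{theorem}

This covers the WKB states $u(x)e^{iS(x)/h}$ with $S$ smooth and $\nabla S\neq0$ almost everywhere.

\section{Proof of Theorem \ref{th1}}\label{pf1}

In order to obtain Theorem \ref{th2} as well, we consider $n\in\{1,2\}$ copies of the particle in the same medium. From now on $x=(x^1,\dots,x^n)$ and $v=(v^1,\dots,v^n)$ belong to $\R^{3n}$. Potentials are summed over the copies without change of notation: $V(x)=\sum_\iota V(x^\iota)$, $K(x-y)=\sum_\iota K(x^\iota-y)$, and so on. Likewise $\calL$ is the sum of $n$ Landau operators, and $\Q$ is the law of the corresponding process. We prove the following statement.

\begin{proposition}\label{main}
The conclusion of Theorem \ref{th1} holds for $n$ copies, provided that the Wigner measure $\mu_0$ of the initial conditions $\psi^0$ is a probability measure which charges neither the sets $\{v^\iota=0\}$ nor, when $n=2$, the set $\{x^1=x^2\}$.
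\end{proposition}

After some reductions, we adjoin the occupation measure to the Wigner measure. We then introduce the guided dynamics, derive its kinetic equation, and compare it with the true dynamics.

\subsection{Step 0: Reductions and properties of the limit process}

Fix a final time $T>0$. We approximate $\psi^0$ in norm by a multiple of $\Op(a)\psi^0$, with $a\in C_c^\infty$. We may thus assume that $\mu_0$ has compact support, on which no $v^\iota$ vanishes, and that $\||P|^2\psi^0\|\le C$.

Let $\calB\subset\R^3$ be an open ball centered at $0$, whose radius exceeds $|x|+2T|v|+10$ on the support of $\mu_0$. Take $\zeta\in C_c^\infty(\R^3)$ equal to one on $\calB$, and take $x_*$ at distance at least $10$ from $\calB$. Until the end of the proof we replace $V$ by $\zeta V$, and we write $U_t$ for the corresponding propagator.

Fix real functions $\chi_1,\chi_2,\ldots\in C_c^\infty(\calB)$ that are dense in $C_0(\calB)$. The letter $\chi$ denotes a finite real combination $\sum c_k\chi_k$. For $\ell\in\R^{\mathbb N}$ we put $\ell(\chi)=\sum c_k\ell_k$. Define
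\[
\mathcal X=\R^{\mathbb N}\times\R^{3n}\times\R^{3n},\qquad
\Gamma_t(Y)=\Big(\Big(\int_0^t\chi_k(Y(u))du\Big)_{k},\,Y(t),\,\dot Y(t)\Big)\in\mathcal X.
\]
Let $\calS$ be the set of $C^1$ paths on $[0,T]$ with the following properties: the initial data lie in $\operatorname{supp}\mu_0$, each component has constant speed and is injective, and different components have disjoint ranges.

\begin{lemma}\label{paths}
(i) $\Q(\calS)=1$.

(ii) Let $Y\in\calS$. Let $X$ be a Lipschitz path with $|\dot X^\iota|\le|\dot Y^\iota|$ for each $\iota$, $X(T)=Y(T)$, and $\int_0^T\chi_k(X)=\int_0^T\chi_k(Y)$ for all $k$. Then $X=Y$. In particular, $\Gamma_T$ is injective on $\calS$.
\end{lemma}

\begin{proof}
(i) Condition on the initial data. The operator $\partial_t+v\cdot\nabla_x-\Delta_{\mathbb S^2}$ satisfies H\"ormander's condition. Hence, for $t-u\ge\delta>0$, the conditional density of $Y^\iota(t)$ given the path up to time $u$ is bounded, and
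\[
\Q(|Y^\iota(t)-Y^\iota(u)|\le C\rho)\le C_\delta\rho^3.
\]
Summing over a grid of $O(\rho^{-2})$ pairs $(t,u)$ and letting $\rho\to0$ excludes self-intersections with $t-u\ge\delta$. By independence, the same argument excludes $Y^1(t)=Y^2(u)$ with $\max(t,u)\ge\delta$. We conclude by letting $\delta\to0$ and using $Y^1(0)\ne Y^2(0)$.

(ii) The components of both paths stay in $\calB$, so their total occupation measures coincide, and so do the supports of these measures. By connectedness, the range of $X^\iota$ is the embedded $C^1$ arc traced by $Y^\iota$. Thus $X^\iota$ visits $Y^\iota(0)$ and then travels along the arc to $Y^\iota(T)$. The arc has length $T|\dot Y^\iota|$, so the bound on the speed forces $X^\iota=Y^\iota$.
\end{proof}

\subsection{Step 1: The medium records the path}

\begin{lemma}\label{shift}
Let $F_h$ be uniformly bounded functionals of a bounded continuous real potential on $\R^3$, such that $|F_h[W]-F_h[W']|\le Ch^{-1}\sup|W-W'|$. Then
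\[
\E F_h[\zeta V-h\chi]-\E F_h[\zeta V]\to0.
\]
\end{lemma}

\begin{proof}
Move each point $y$ of $\eta$ to $y+\gamma\nabla\chi(y)$, where $\gamma=-\lambda/(4\pi ZN)$. The result is a Poisson process of intensity $N'=N(1-\gamma\Delta\chi+O(\gamma^2))$, and $N'=N$ outside $\operatorname{supp}\chi$. The total variation distance between the two laws is at most
\[
C\|\sqrt{N'}-\sqrt N\|_{L^2}\le C|\gamma|\sqrt N\to0.
\]
Let $V'$ be the potential of the displaced configuration. It suffices to show that $\E\sup|\zeta(V'-V)+h\chi|=o(h)$.

We have $-\Delta K=4\pi\varrho_L$, and $K_0*\Delta\chi(x_*)=0$. Therefore, locally uniformly,
\[
\E(V'-V)=4\pi qN\gamma\,\varrho_L*\chi+O(qN\gamma^2)=-h\chi+o(h).
\]
The centered part of $V_j'-V_j$ is a first order Poisson integral. Its kernel is bounded by $C|\gamma|q2^{2j}$ and supported in a ball of radius $C2^{-j}$. As in \eqref{Vj}, its supremum has mean at most $C|\gamma|2^{j(1/2+\eps)}$. The sum over $j$ is $O(|\gamma|L)=O(\lambda L^{-2})=o(h)$.
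\end{proof}

Call a family of maps $W\mapsto\Phi_h[W]\in L^2(\R^{3n})$ \emph{admissible} if it is uniformly bounded and has Lipschitz constant $O(h^{-1})$. All states used below are admissible, by Duhamel's formula. We abbreviate
\[
\Phi=\Phi_h[\zeta V],\qquad \Phi^\chi=\Phi_h[\zeta V-h\chi].
\]
We pass to subsequences without further mention. This is harmless because the final limit is identified uniquely.

\begin{lemma}\label{meas}
For every admissible $\Phi$ there is a positive measure $\mu^\Phi$ on $\mathcal X$, of mass at most $\limsup\E\|\Phi\|^2$, such that
\[
\E\langle\Phi,\Op(a)\Phi^\chi\rangle\to\int e^{i\ell(\chi)}a(x,v)\,d\mu^\Phi\qquad\text{for all }\chi\text{ and all }a\in C_c^\infty.
\]
For each Borel set $E$, the map $\Phi\mapsto\mu^\Phi(E)^{1/2}$ is a seminorm. If $b$ is a fixed bounded symbol with bounded derivatives, then $\mu^{\Op(b)\Phi}=|b|^2\mu^\Phi$.
\end{lemma}

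\begin{proof}
The left side is uniformly Lipschitz in $\chi$ and asymptotically bounded by $C\sup|a|$. Along a subsequence it therefore has a limit $F(\chi,a)$ for all $\chi$ and $a$. By Lemma \ref{shift},
\[
F(\chi'-\chi,a)=\lim\E\langle\Phi^\chi,\Op(a)\Phi^{\chi'}\rangle.
\]
For $a\ge0$, the sharp G\aa rding inequality shows that $F(\cdot,a)$ is positive definite. By the theorems of Bochner and Kolmogorov, it is the Fourier transform of a positive measure on $\R^{\mathbb N}$. This measure depends linearly on $a$, which defines $\mu^\Phi$. By uniqueness of the Fourier transform, $\mu^\Phi(E)$ is a nonnegative quadratic form in $\Phi$. The last assertion follows from the symbolic calculus.
\end{proof}

Let $\pi(\ell,x,v)=(\ell,x,\sigma)$, where $\sigma=(|v^1|,\dots,|v^n|)$.

\begin{lemma}\label{curves}
Let $\Phi$ be admissible. The measures $\pi_\#\mu^{U_t\Phi}$, $0\le t\le T$, are the marginals of a measure on Lipschitz curves that satisfy
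\[
\dot\ell_k=\chi_k(X),\qquad |\dot X^\iota|\le\sigma^\iota,\qquad \dot\sigma=0.
\]
\end{lemma}

\begin{proof}
Let $H_\iota$ be the Hamiltonian of the copy $\iota$. Let $\Pi=\prod_\iota b_\iota(H_\iota)$, with $b_\iota\in C_c^\infty(\R)$ real. For $\Psi=U_t\Phi$ and $\varphi\in C_c^\infty(\R^{3n})$ we have the identity
\[
\frac d{dt}\langle\Pi\Psi,\varphi\Psi^\chi\rangle=\langle\Pi\Psi,(\Op(v\cdot\nabla\varphi)+i\varphi\chi)\Psi^\chi\rangle.
\]
By \eqref{Vj}, $\sup|\zeta V|\to0$ in every $L^p$. The Helffer--Sj\"ostrand formula then shows that $(1+|P|)(\Pi-\prod b_\iota(|P^\iota|^2/2))$ tends to zero in mean operator norm. Consequently the measures $\pi_\#\mu^{U_t\Phi}$ exist for all $t$ along one subsequence. They solve a continuity equation with vector field $((\chi_k(x))_k,\tilde v,0)$, where $\tilde v$ is the conditional mean of $v$ given $(t,\ell,x,\sigma)$ under the time-integrated limit measure. In particular $|\tilde v^\iota|\le\sigma^\iota$.

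We apply the superposition principle \cite[Theorem 7.1]{AT} on each set $\{i\le|\sigma|<i+1\}$. It states that a weakly continuous family of probability measures on $\R^{\mathbb N}$, which solves a continuity equation whose vector field has integrable components, is the family of marginals of a measure on integral curves.
\end{proof}

\subsection{Step 2: The guided dynamics}

Fix a path $\bar x\in\calS$ and let $\bar v$ be its velocity. By compactness, there are $c_0,s_0\in(0,1)$ such that, for $0\le u\le t\le T$ and $0\le s\le s_0$,
\begin{equation}\label{chord}
|\bar x^\iota(t)+s\bar v^\iota(t)-\bar x^{\iota'}(u)|\ge
\begin{cases}c_0(s+t-u),&\iota=\iota',\\ c_0,&\iota\ne\iota'.\end{cases}
\end{equation}
Let $\varpi\in C_c^\infty(\R^{3n})$ be real and equal to $|v|^2/2$ for $|v|\le4$. For a small $r>0$, put
\[
\omega_t(v)=\bar v(t)\cdot v-\tfrac12|\bar v(t)|^2+r^2\varpi\big((v-\bar v(t))/r\big).
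\]
Then $\omega_t(v)=|v|^2/2$ on $B(\bar v(t),4r)$, while $\nabla\omega_t=\bar v(t)+O(r)$ everywhere. Let $U'(t,u)$ be the propagator of $\omega_t(P)+\zeta V$.

A \emph{cutoff} is a function $a(v)$ of class $\log^2\lambda$, with values in $[0,1]$ and support in a fixed ball. A \emph{guided propagator} is a time-ordered product
\[
\mathcal U(t,u)=U'(t,t_l)\,a_l(P)\,U'(t_l,t_{l-1})\cdots a_1(P)\,U'(t_1,u)
\]
with at most $C\log\lambda$ cutoffs. A \emph{guided state} is a vector $\Phi_t=\mathcal U(t,0)\zeta_0\psi^0$. Here $0\le\zeta_0\le1$ is a fixed smooth function of $x$, equal to one on $B(\bar x(0),r)$ and supported in $B(\bar x(0),2r)$. All estimates below are uniform over guided states.

\begin{lemma}\label{speed}
There is a numerical constant $C_0$ with the following property. If
\[
\operatorname{dist}(E+\bar x(t)-\bar x(u),F)\ge C_0r(t-u)+L^{-1},
\]
then $\|\mathbf 1_F\,\mathcal U(t,u)\mathbf 1_E\|$ is negligible. This remains true, uniformly, when $\zeta V$ is replaced by any bounded real time-dependent potential on $\R^{3n}$.
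\end{lemma}

\begin{proof}
We use the method of Combes and Thomas \cite{CT}. In the frame moving with $\bar x$, the kinetic term is, up to a constant, the convolution with a kernel $k_t$ such that $\int|z||k_t(z)|dz\le Chr$. Let $\rho=1/(h\sqrt\lambda)$. Truncating $k_t$ and the kernels of the cutoffs to $|z|\le1/\rho$ changes $\mathcal U$ by a negligible amount.

Conjugate by $e^{\rho\varphi}$, where $\varphi$ is bounded and $1$-Lipschitz. The potential is unchanged. The kinetic term changes by at most $C_0\rho hr$ in norm, and each cutoff has norm at most $\log^C\lambda$. The conjugated product thus has norm at most $\exp(C_0\rho r(t-u)+C\log^2\lambda)$. We conclude by taking for $\varphi$ a truncated distance to $E$, since $\rho/L=\sqrt\lambda$.
\end{proof}

In particular, a guided state is negligible outside $B(\bar x(t),C_1r)$, with $C_1=C_0T+3$. We now fix $r$ so that $(C_0+C_1)r\le c_0/100$. Constants may depend on $\bar x$ and $r$.

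The next lemma describes how a guided state depends on a charge located ahead of it. Let $J\le j_*$ be large, and let
\[
\tau_J=2^{-(1-\eps)J},\qquad z\in B(\bar x(t),3C_1r),\qquad Q=B(z,2^{1-J}).
\]
Let $\calY\subset\calY'\subset\R^3$ be the neighborhoods of radii $c_0\tau_J/20$ and $c_0\tau_J/10$ of the set
\[
\{z^\iota+sv^\iota:\ 1\le\iota\le n,\ \tau_J\le s\le s_0,\ |v-\bar v(t)|\le3r\}.
\]

\begin{lemma}\label{ahead}
There is a random linear form $G(\eta)$ on bounded operators, of norm at most one, with the following properties.

(i) The difference $\langle\Phi_t,A\Phi_t^\chi\rangle-G(\eta)(A)$ is negligible, uniformly over $A=\mathbf 1_QA\mathbf 1_Q$ with $\|A\|\le1$.

(ii) For $y\in\calY'$, we have $\|\partial_y^\alpha G(\eta+\delta_y)\|\le C_\alpha\tau_J^{-|\alpha|}$.

(iii) For $y\in\calY'$, we have $\nabla_yG(\eta+\delta_y)=\mathsf w(y,\eta+\delta_y)$. Here, for each configuration $\eta$, the field $\mathsf w(\cdot,\eta)$ is divergence free on $\calY'$ and satisfies $\|\partial_y^\alpha\mathsf w(y,\eta)\|\le C_\alpha\lambda^{-1}\tau_J^{-1-|\alpha|}$.
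\end{lemma}

\begin{proof}
For $u\le t$, put $z_u=z-\bar x(t)+\bar x(u)$ and $\mathcal C_u=B(z_u,C_0r(t-u)+2^{2-J})$. Define $G(\eta)(A)$ as $\langle\Phi_t,A\Phi_t^\chi\rangle$ computed with $\zeta V$ replaced, at time $u$, by
\[
\mathbf 1_{\mathcal C_u}(x)\,(V(x)-V(z_u)).
\]
Subtracting $V(z_u)$ multiplies both vectors by the same phase. So (i) follows from Duhamel's formula and Lemma \ref{speed}, applied with $F=Q$ and $E$ the complement of $\mathcal C_u$.

Adding a charge at $y$ adds to this potential the function
\[
W_y(u,x)=q\,\mathbf 1_{\mathcal C_u}(x)\big(K(x-y)-K(z_u-y)\big).
\]
If $y\in\calY'$, $x\in\mathcal C_u$ and $J$ is large, then \eqref{chord} gives $|x^\iota-y|\ge c(\tau_J+t-u)$ for every $\iota$. This distance exceeds the radius of a charge, so $W_y$ is harmonic in $y$. Moreover, for $|\alpha|\ge1$,
\[
\frac1h\int_0^t\sup_x|\partial_y^\alpha W_y(u,x)|\,du\le\frac{C_\alpha q}h\int_0^t\frac{du}{(\tau_J+t-u)^{1+|\alpha|}}\le\frac{C_\alpha}{\lambda\,\tau_J^{|\alpha|}}.
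\]
Repeated use of Duhamel's formula gives (ii). For (iii), let $\mathsf w(y,\eta)$ be the derivative of $G(\eta)$ with respect to the potential in the direction $\nabla_yW_y$. Its divergence is the derivative in the direction $\Delta_yW_y=0$, and its bounds follow from the last display.
\end{proof}

\subsection{Step 3: Perturbed test functions}\label{step3}

Let $\zeta_1$ be a smooth function of $x-\bar x(t)$, equal to one on $B(\bar x(t),3C_1r/2)$ and supported in $B(\bar x(t),2C_1r)$. For a random symbol $g$ supported in $|v-\bar v(t)|\le3r$, set
\[
\langle g\rangle_t=\E\langle\Phi_t,\Op(\zeta_1g)\Phi_t^\chi\rangle,\qquad
\|g\|_*=\Big\|\max_{|\alpha|+|\alpha'|\le n_0}\sup\,L^{-|\alpha|}\lambda^{-|\alpha'|/2}|\partial_x^\alpha\partial_v^{\alpha'}g|\Big\|_{30}.
\]
The supremum is over $|x-\bar x(t)|\le2C_1r$ and $|v-\bar v(t)|\le3r$. In the variables $Lx$ and $\sqrt\lambda\,v$, the Planck constant becomes $hL\sqrt\lambda=\lambda^{-1/2}$. So the usual calculus applies, and $\|g\|_*$ controls the $L^{30}$ norm of $\|\Op(\zeta_1g)\|$.

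The truncated Moyal expansion of $\frac ih[V_j,\Op(g)]$ is
\[
\Theta_jg=\sum_{1\le|\alpha|\le n_1,\ |\alpha|\text{ odd}}c_\alpha h^{|\alpha|-1}\partial_x^\alpha V_j\,\partial_v^\alpha g
=-\nabla V_j\cdot\nabla_vg+\cdots.
\]
We fix the numerical constants $n_1$ and then $n_0$ so large that, after summing over $j$, the remainder has mean operator norm $O(\lambda^{-100})\|g\|_*$. All the bounds on $\|\cdot\|_*$ below hold with any fixed exponent in place of $30$, so we may use H\"older's inequality for products.

\begin{proposition}\label{ptf}
Let $\Phi_t=U'(t,t_0)\Phi_{t_0}$, $t\in[t_0,t_1]$, be guided states. Let $j_0$ be large. Let $a(x,v)$ be of class $j_0^2$, and supported in $|v-\bar v(t)|\le3r$ for all $t\in[t_0,t_1]$. Suppose that $j_0\le C\log\lambda$. There are random symbols $g_1,g_2$, whose supports in $v$ are contained in that of $\nabla_va$, such that
\begin{equation}\label{gen}
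\Big|\frac d{dt}\langle a+g_1\rangle_t-\langle v\cdot\nabla_xa+\calL a+i\chi(a+g_1)+g_2\rangle_t\Big|\le C2^{-10j_0}+C\lambda^{-100}+C_\chi\lambda^{-1},
\end{equation}
where $C_\chi=0$ if $\chi=0$, and
\[
\|g_1\|_*\le C\kappa2^{-j_0/3},\qquad \|g_2\|_*\le C2^{2j_0/3}.
\]
If $a$ and $j_0$ are fixed, then $\|g_2\|_*\to0$ as $\lambda\to\infty$, uniformly in $t$.
\end{proposition}

The collision operator will come from the random matrices
\[
D_J(x,v)=\sum_{y\in\eta}\varphi_J(y),\qquad
\varphi_J(y)=q^2\,\nabla_xK(x-y)\otimes\int_0^{\tau_J}\nabla_xK_J(x+uv-y)\,du.
\]

\begin{lemma}\label{DJ}
For $j_0$ large, $\sum_{J>j_0}(\|D_J\|_*+\|\nabla_vD_J\|_*)\le C$. For fixed $j_0$, the sum $\sum_{J>j_0}D_J$ converges in the same norm to the block diagonal matrix with blocks $D(v^\iota)$.
\end{lemma}

\begin{proof}
We start with the mean. Let $R_J=\kappa^2K*K_J=-4\pi\kappa^2\varrho_L*K_J^{(1)}$. This function is supported in $B(0,C2^{-J})$, so for $J$ large the diagonal blocks of $\E D_J$ are
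\[
-\int_0^\infty\nabla^2R_J(uv^\iota)\,du=\frac1{8\pi|v^\iota|}\Big(I-\frac{v^\iota\otimes v^\iota}{|v^\iota|^2}\Big)\int_0^\infty\xi^3\hat R_J(\xi)\,d\xi.
\]
Each of these is $O(\kappa^2)$, and $j_*\kappa^2\le C$. Furthermore,
\[
\sum_{J>j_0}\int_0^\infty\xi^3\hat R_J\,d\xi=16\pi^2\kappa^2\int_0^\infty\hat\varrho(\xi/L)^2\big(1-\hat\theta(2^{-j_0}\xi)\big)\frac{d\xi}\xi\to64\pi^2Z^2,
\]
because $\kappa^2\log L\to4$. This gives $D(v^\iota)$. In an off-diagonal block, \eqref{chord} shows that the factor $\nabla K$ is bounded. The mean of such a block is therefore $O(\kappa^22^{-J})$.

We turn to the fluctuation $I_1(\varphi_J)$. In a diagonal block, $\varphi_J$ is supported within $C2^{-J}$ of the half line $x^\iota+\R_+v^\iota$, and
\[
|\varphi_J|+|\nabla_v\varphi_J|\le Cq^2\min(L,|x^\iota-y|^{-1})^2\;2^J(1+2^J|x^\iota-y|).
\]
Both the supremum of this function and its norm in $L^2(Ndy)$ are at most $C\kappa^22^J/L$. The same bounds hold for the off-diagonal blocks. They also hold for the weighted derivatives in $\|\cdot\|_*$, since a further derivative costs at most $CL$ in $x$ and $C2^{\eps J}\le C\sqrt\lambda$ in $v$.

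Let $X(x,v)$ be one of these Poisson integrals divided by $\kappa^22^J/L$. The exponential formula gives $\E e^{\beta|X|}\le C_\beta$ for every $\beta>0$. The gradient of $X$ is polynomially bounded in $\lambda$, so its supremum can be computed, up to $o(1)$, on a grid of $\lambda^C$ points. Hence $\|\sup|X|\|_p\le C\beta^{-1}\log\lambda+C_{\beta,p}$. Since $\sum_J2^J/L\le2$ and $\kappa^2\log\lambda=1$, the sum of the norms of the fluctuations has upper limit at most $C/\beta$. As $\beta$ is arbitrary, it tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ptf}]
\emph{The correctors.} A \emph{chain} is a sequence $\bj=(j_1,\dots,j_m)$ of scales with
\[
j_1>j_0,\qquad j_i>S_{i-1}/2\quad(2\le i\le m),\qquad\text{where } S_i=j_1+\dots+j_i.
\]
We write $S=S_m$, $J=\max j_i$ and $\bj'=(j_1,\dots,j_{m-1})$, with $S_0=0$. Then
\begin{equation}\label{chain}
S_i\ge\tfrac32S_{i-1},\qquad m\le C\log S,\qquad \sum_iS_i\le3S,\qquad j_m>S/3.
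\end{equation}
Set $A_\emptyset=a$. Given $A_{\bj'}=I_{m-1}(f')$, let $B_\bj$ be the term of order $m$ in the expansion \eqref{prod} of $\Theta_{j_m}A_{\bj'}$. Define
\[
A_\bj(x,v)=\int_0^{\tau_J}B_\bj(x+uv,v)\,du,\qquad B_\bj^+(x,v)=B_\bj(x+\tau_Jv,v),\qquad g_1=\sum_\bj A_\bj,
\]
where the sum is over nonempty chains. Note that $v\cdot\nabla_xA_\bj=B_\bj^+-B_\bj$. Let $T_{\bj,i,j}$ be the part of $\Theta_jA_\bj$ in which the kernel of $V_j$ is merged with $y_i$. The terms $B_\bj$ cancel, and we obtain
\begin{equation}\label{ident}
\Big(v\cdot\nabla_x+\sum_j\Theta_j\Big)(a+g_1)=v\cdot\nabla_xa+\calL a+g_2+\sum_\bj B_\bj^+,
\end{equation}
where $g_2$ is defined by
\begin{equation}\label{g2}
\calL a+g_2=\sum_{j\le j_0}\Theta_ja+\sum_\bj\Big(\sum_{j\le S/2}\Theta_jA_\bj+\sum_{j>S/2}\sum_{i=1}^mT_{\bj,i,j}\Big).
\end{equation}
Every term of $g_1$ and $g_2$ contains a derivative of $a$ in $v$. This proves the statement on the supports.

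\medskip\noindent
\emph{Size of the correctors.} We write $X\lesssim X'$ for $X\le C2^{C'\eps S}X'$, where $C'$ is a numerical constant independent of $\eps$. The kernel of $A_\bj$ is an integral over $u_1,\dots,u_m$ of a sum of products of derivatives of $a$ and of the functions
\[
qK_{j_i}\big(x+(u_i+\dots+u_m)v-y_i\big),\qquad\text{where } 0\le u_l\le\tau_{j_i}\text{ for }l\ge i.
\]
A derivative in $v$ of the $i$-th function costs at most $Cm2^{\eps j_i}$. At most $n_1$ such derivatives are taken at each stage, so by \eqref{chain} their total cost is $\lesssim1$. The Leibniz rule, the bounds of class $j_0^2$, and the constants in \eqref{mom} and \eqref{Kj} contribute at most $(Cmj_0)^{Cm}\lesssim1$. Here we use that $K_{j_*}$ is differentiated a bounded number of times: by \eqref{chain}, at most two entries follow an entry equal to $j_*$.

The kernel of $A_\bj$ is therefore $\lesssim\prod_iq2^{j_i}$. It is supported in a product of sets $E_i$ with $N|E_i|\lesssim w_{j_i}^2$. We apply \eqref{mom} and \eqref{size}, and then the Sobolev embedding in $(x,v)$ at scale $2^{-S}$ with an exponent larger than $12/\eps$. This gives
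\begin{equation}\label{Aj}
\|A_\bj\|_*\lesssim\kappa^m2^{-S/2}.
\end{equation}
The same bound holds after $n_1$ more derivatives in $v$. Also, any fixed number of further weighted derivatives costs only a constant, since $Cmj_0^22^{\eps S}\le\lambda^{1/4}$ for small $\eps$ and large $\lambda$.

The number of chains with a given $S$ is at most $S^{C\log S}\lesssim1$. We fix $\eps$ so small that all the factors hidden in $\lesssim$ are together at most $C2^{S/20}$. Then \eqref{Aj} gives the bound on $g_1$. Call a term \emph{small} if its norm is $\lesssim\kappa2^{-S/10}$. The sum of small terms over all chains is $O(\kappa)$.

\medskip\noindent
\emph{The terms of \eqref{g2}.} By \eqref{Vj}, the first sum has norm at most $C\kappa2^{2j_0/3}$. By \eqref{Vj} and \eqref{Aj}, the sum $\sum_{j\le S/2}\Theta_jA_\bj$ is small.

Merging multiplies the bound on the kernel by $q2^{2j}$. It also replaces the weight $w_{j_i}$ by $\min(w_j,w_{j_i})$ or by its square. Since
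\[
q2^{2j}\min(w_j,w_{j_i})^2/w_{j_i}\le\kappa2^{j_i/2-|j-j_i|},
\]
we find, allowing a factor $2^{\eps j}$ for the Sobolev embedding,
\begin{equation}\label{T}
\|T_{\bj,i,j}\|_*\lesssim\kappa^22^{-(S-j_i)/2-|j-j_i|/2}\qquad\text{for all }j\ge0.
\end{equation}
The sum over $j$ is small whenever $S-j_i\ge S/5$. By \eqref{chain}, this leaves only the case $i=m$ and $j_m>4S_{m-1}$, in which $J=j_m>4S/5$. In that case we claim that
\begin{equation}\label{lead}
\sum_{j>S/2}T_{\bj,m,j}=\nabla_v\cdot\big(D_J\nabla_vA_{\bj'}\big)+\text{a small term}.
\end{equation}
Indeed, each of the following four changes produces a small error.
\begin{itemize}
\item[(a)] We add the terms with $j\le S/2$. For these, $|j-J|\ge3S/10$ in \eqref{T}.
\item[(b)] We drop the terms with $|\alpha|>1$ in $\Theta_j$ and in $\Theta_J$. By \eqref{size}, they carry an additional factor $\lambda^{-2}\le2^{-J/2}$.
\item[(c)] In the last time integral, we evaluate $\nabla_vf'$ at $(x,v)$ instead of $(x+uv,v)$. The difference carries an additional factor $\lesssim\tau_J2^{S_{m-1}}\lesssim2^{-3J/4}$.
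\item[(d)] We are now left with $\nabla_v\cdot[I_m(\varphi_J(y_m)\nabla_vf')+(N\int\varphi_J)\nabla_vA_{\bj'}]$. By \eqref{prod}, this differs from the main term of \eqref{lead} by terms in which $\varphi_J$ is merged with some $y_i$, $i<m$. Splitting $K$ into the pieces $K_j$ again, we see that these terms obey \eqref{T} for $i=m$, with the weight $w_{j_i}$ of the merged variable removed. This gains a factor $w_{j_i}^{-1}\le2^{-3(J-j_i)/2}\le2^{-J}$.
\end{itemize}
We now sum \eqref{lead} over $J$, for fixed $\bj'$, using Lemma \ref{DJ}. The nonempty chains $\bj'$ contribute $O(\kappa)$ in total, by \eqref{Aj}. The empty chain contributes $\nabla_v\cdot(\sum_{J>j_0}D_J\nabla_va)$. This has norm at most $Cj_0^C$, and it converges to $\calL a$ if $a$ and $j_0$ are fixed. Both assertions on $g_2$ follow.

\medskip\noindent
\emph{The terms $B_\bj^+$.} We show that
\begin{equation}\label{null}
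|\langle B_\bj^+\rangle_t|\le C2^{-11S}+\text{a negligible quantity}.
\end{equation}
Use a partition of unity in $x$ to split $\zeta_1B_\bj^+$ into at most $C2^{6J}$ symbols $I_m(f)$, each supported in a ball $B(z,2^{-J})$. Since $2^{-J}\ge h\lambda$, the operator $A=\Op(I_m(f))$ equals $\mathbf 1_QA\mathbf 1_Q$ up to a negligible error. We may thus use the form $G$ of Lemma \ref{ahead}, which we now regard as acting on symbols.

Choose $i$ with $j_i=J$. The variable $y_i$ enters $f$ only through derivatives of $K_J(x+sv-y_i)$, with $\tau_J\le s\le m\tau_J\le s_0$. By \eqref{Kj}, we can write $f=\Delta_{y_i}^lf^{(l)}$ for $l\le M$, where $f^{(l)}$ is supported in $y_i\in\calY$ and carries an additional factor $2^{-2lJ}$. In particular $\int f\,dy_i=0$, and \eqref{dual} gives
\[
\mathcal E:=\E\,G(\eta)(I_m(f))=N\int\E\,G(\eta+\delta_y)\big(I_{m-1}(f|_{y_i=y})\big)\,dy.
\]
Below we bound the multiple integrals crudely by $C2^{2S}$, and we use $S\le3J$.

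Suppose first that $2^{100J}\ge\lambda$, so that $N\le2^{1200J}$. Integrating $\Delta_y^M$ by parts and using Lemma \ref{ahead}(ii), we get
\[
|\mathcal E|\le CN2^{2S}(2^{-J}/\tau_J)^{2M}\le C2^{-700J}.
\]

Suppose now that $2^{100J}<\lambda$. We integrate by parts once and use Lemma \ref{ahead}(iii). Since $\mathsf w(\cdot,\eta)$ is divergence free, it may be subtracted:
\[
\mathcal E=-N\int\E\big[\mathsf w(y,\eta+\delta_y)-\mathsf w(y,\eta)\big]\big(I_{m-1}(\nabla_{y_i}f^{(1)}|_{y_i=y})\big)\,dy.
\]
Multiply $\mathsf w$ by a deterministic bump function that equals one on $\calY$ and is supported in $\calY'$. Fourier inversion then gives, on $\calY$,
\[
\mathsf w(y,\eta)=\int\hat{\mathsf w}(\xi,\eta)e^{i\xi\cdot y}d\xi,\qquad \|\hat{\mathsf w}(\xi,\eta)\|\le C\lambda^{-1}\tau_J^{-5}(1+|\xi|)^{-4}.
\]
Reading \eqref{dual} from right to left, we obtain
\[
\mathcal E=-\int\E\,\hat{\mathsf w}(\xi,\eta)\big(I_m(e^{i\xi\cdot y_i}\nabla_{y_i}f^{(1)})\big)\,d\xi.
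\]
The bound \eqref{mom} is insensitive to the factor $e^{i\xi\cdot y_i}$. Hence $|\mathcal E|\le C\lambda^{-1}2^{5J+2S}\le C2^{-89J}$. In both cases, summing over the pieces gives \eqref{null}.

\medskip\noindent
\emph{Conclusion.} Let $g=a+g_1$. The function $\omega_t$ is quadratic near the support of $g$. The terms in which $\zeta_1$ is differentiated are negligible, by Lemma \ref{speed}. Therefore
\[
\frac d{dt}\langle g\rangle_t=\Big\langle v\cdot\nabla_xg+\sum_j\Theta_jg+i\chi g\Big\rangle_t+O(\lambda^{-100}+C_\chi\lambda^{-1}).
\]
Now \eqref{gen} follows from \eqref{ident} and \eqref{null}.
\end{proof}

\subsection{Step 4: Comparison with the true dynamics}

Let $T_i=2^{-i}T$. Take $i_0$ large, and set $\vartheta=T_{i_0}$ and $t_l=l\vartheta$. We may assume that $|\bar v(t)-\bar v(t_l)|\le r/4$ on $[t_l,t_{l+1}]$. The constants below do not depend on $\vartheta$ or $l$.

\begin{lemma}\label{turn}
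Let $i\ge i_0$ satisfy $T_i\ge h^2/2$, and let $[t,t+T_i]\subset[t_l,t_{l+1}]$. Let $b$ be a cutoff supported in $B(\bar v(t_l),\rho)$, where $r\le\rho\le2r$. Let $0\le b'\le1$ equal one on $B(\bar v(t_l),\rho+ri^{-2})$. Then, for every guided state $\Phi$ at time $t$,
\[
\E\|(1-b'(P))\,U'(t+T_i,t)\,b(P)\Phi\|^2\le CT_i^6.
\]
\end{lemma}

\begin{proof}
Choose cutoffs $b^{(0)}=b,b^{(1)},\dots,b^{(40)}$ supported in $\{b'=1\}$. For $k\ge1$, we require that $b^{(k)}$ be of class $i^2$ and equal to one within distance $ci^{-2}$ of $\operatorname{supp}b^{(k-1)}$. Put
\[
\mathsf m_k=\sup_{t\le u\le t+T_i}\E\|(1-b^{(k)}(P))\,U'(u,t)\,b(P)\Phi\|^2.
\]
For $k\ge1$ the expectation vanishes at $u=t$. Apply Proposition \ref{ptf} with $\chi=0$, $j_0=i$ and $a=1-(1-b^{(k)})^2$. Each of the symbols $g=g_1$, $g_2$, $\calL a$ is supported at distance at least $c/\log^2\lambda$ from $\operatorname{supp}b^{(k-1)}$. Up to a negligible error, we may thus insert $1-b^{(k-1)}(P)$ on both sides of $\Op(\zeta_1g)$. Since guided states have norm at most one, H\"older's inequality gives $|\langle g\rangle_u|\le C\|g\|_*\mathsf m_{k-1}^{29/30}$, again up to a negligible error. Integrating \eqref{gen} and using the conservation of the norm, we obtain
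\[
\mathsf m_k\le CT_i^{1/3}\mathsf m_{k-1}^{29/30}+CT_i^{10}.
\]
As $\mathsf m_0\le1$, it follows that $\mathsf m_k\le CT_i^{10(1-(29/30)^k)}$. For $k=40$ the exponent exceeds $6$.
\end{proof}

Let $a_l$ be a cutoff of class $1$, equal to one on $B(\bar v(t_l),r)$ and supported in $B(\bar v(t_l),3r/2)$. Define the guided states
\[
\Psi_0=\zeta_0\psi^0,\qquad \Psi_{l+1}=U'(t_{l+1},t_l)\,a_l(P)\Psi_l.
\]

\begin{lemma}\label{comp}
We have $\limsup_{\lambda\to\infty}\E\|(U_\vartheta-U'(t_{l+1},t_l))\,a_l(P)\Psi_l\|^2\le C\vartheta^6$.
\end{lemma}

\begin{proof}
Define $i_1$ by $h^2/2<T_{i_1}\le h^2$. Set $b_{i_0}=a_l$, $\rho_{i_0}=3r/2$ and $\rho_{i+1}=\rho_i+2ri^{-2}$. For $i_0$ large, all the $\rho_i$ are at most $2r$. Let $b_{i+1}$ be a cutoff of class $i^2$, equal to one on $B(\bar v(t_l),\rho_i+ri^{-2})$ and supported in $B(\bar v(t_l),\rho_{i+1})$. Let $e_i^2$ be the supremum of
\[
\E\|(U_{T_i}-U'(t+T_i,t))\,b_i(P)\Phi\|^2
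\]
over the intervals $[t,t+T_i]\subset[t_l,t_{l+1}]$ and the guided states $\Phi$ at time $t$ with at most $l+i$ cutoffs. With $t'=t+T_{i+1}$, we have
\begin{align*}
(U_{T_i}-U'(t+T_i,t))b_i\Phi={}&U_{T_{i+1}}\big(U_{T_{i+1}}-U'(t',t)\big)b_{i+1}b_i\Phi\\
&+\big(U_{T_{i+1}}-U'(t+T_i,t')\big)U'(t',t)b_i\Phi.
\end{align*}
In the last term we insert $b_{i+1}+(1-b_{i+1})$ to the left of $U'(t',t)$. Lemma \ref{turn} gives
\[
e_i\le2e_{i+1}+CT_i^3,\qquad\text{hence}\qquad e_{i_0}\le C\vartheta^3+Ch^{-2}e_{i_1}.
\]

It remains to see that $e_{i_1}$ is negligible. By Duhamel's formula, it suffices to show that $(\omega_u(P)-|P|^2/2)U'(u,t)b_{i_1}(P)$ is negligible for $0\le u-t\le h^2$. Expand $U'(u,t)$ in powers of $\zeta V$. The remainder of order $k$ is $O(h^k)$ in the graph norm of $|P|^2$. By \eqref{Vj}, each factor $\zeta V$ changes the momentum by at most $\lambda^{-1/2}$, up to a negligible error. The terms of lower order therefore have momentum in $B(\bar v(u),4r)$, where $\omega_u(v)=|v|^2/2$.
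\end{proof}

\subsection{Step 5: Lower bound along a path and conclusion}

The process $\Gamma_t(Y)$ is Markov, with generator
\[
\mathcal A=v\cdot\nabla_x+\calL+\sum_k\chi_k(x)\partial_{\ell_k}.
\]
Let $\mathsf P_l$ be its transition kernel over a time $\vartheta$, with killing when $v$ leaves $B(\bar v(t_l),2r)$.

\begin{lemma}\label{dom}
We have $\mu^{\Psi_{l+1}}\ge(a_l^2\mu^{\Psi_l})\mathsf P_l$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{ptf} to $\Phi_t=U'(t,t_l)a_l(P)\Psi_l$ with a fixed test function. Let $\lambda\to\infty$ and then $j_0\to\infty$. On the set $O=\{|v-\bar v(t_l)|<11r/4\}$, we find that the positive measures $\mu_t=\mu^{\Phi_t}$ exist for all $t\in[t_l,t_{l+1}]$ along one subsequence, and that they solve $\partial_t\mu_t=\mathcal A^*\mu_t$. By Fourier inversion in $\ell$, this equation can be tested against smooth compactly supported functions of finitely many coordinates.

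Let $\varphi\ge0$ be such a function, supported in $|v-\bar v(t_l)|<2r$. Let $c(v)\ge0$ be smooth and bounded, with zero set $\{|v-\bar v(t_l)|\le2r\}$. Let $u_\beta$ be the smooth Feynman--Kac solution of
\[
(\partial_t+\mathcal A)u_\beta=\beta c\,u_\beta,\qquad u_\beta(t_{l+1})=\varphi.
\]
Then $u_\beta\ge0$ and $u_\beta(t_l)\ge\mathsf P_l\varphi$. As $\beta\to\infty$, $u_\beta$ tends to zero uniformly on $|v-\bar v(t_l)|\ge5r/2$, since the process must cross a region where $c$ is bounded below in order to reach $\operatorname{supp}\varphi$.

Given $\gamma>0$, let $F$ be smooth, convex and nondecreasing, vanishing near $0$, with $z-\gamma\le F(z)\le z$ for $z\ge0$. For large $\beta$, the function $F(u_\beta)$ is compactly supported in $O$, and $(\partial_t+\mathcal A)F(u_\beta)\ge0$. Thus
\[
\int\varphi\,d\mu_{t_{l+1}}\ge\int F(u_\beta(t_l))\,d\mu_{t_l}\ge\int\mathsf P_l\varphi\,d\mu_{t_l}-\gamma.
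\]
The lemma follows, since $\mu_{t_l}=a_l^2\mu^{\Psi_l}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The initial condition does not depend on the potential, so $\mu^{\psi^0}=\delta_{\ell=0}\otimes\mu_0$. Define $\nu_0=\mu^{\Psi_0}$ and $\nu_{l+1}=(a_l^2\nu_l)\mathsf P_l$. By Lemma \ref{dom}, $\mu^{\Psi_l}\ge\nu_l$. The mass of $\mu^{\Psi_{l+1}}$ is at most $\lim\E\|a_l(P)\Psi_l\|^2$, which equals $\int a_l^2d\mu^{\Psi_l}$ because guided states are localized in $x$. A process starting in $\operatorname{supp}a_l$ is killed during one step with probability at most $C\vartheta^{10}$. By induction,
\begin{equation}\label{excess}
(\mu^{\Psi_l}-\nu_l)(\mathcal X)\le Cl\vartheta^{10}\le C\vartheta^9.
\end{equation}

Let $\calK$ be a compact subset of the following neighborhood of $\bar x$:
\[
\mathcal G(\bar x)=\{Y\in\calS:\ |Y(0)-\bar x(0)|<r,\ \sup_t|\dot Y(t)-\bar v(t)|<r\}.
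\]
Put $E=\Gamma_T(\calK)$ and $l_*=T/\vartheta$. We have the identity
\begin{align}
U_T\psi^0={}&\Psi_{l_*}+U_T(1-\zeta_0)\psi^0+\sum_{l<l_*}U_{T-t_l}(1-a_l(P))\Psi_l\nonumber\\
&+\sum_{l<l_*}U_{T-t_{l+1}}\big(U_\vartheta-U'(t_{l+1},t_l)\big)a_l(P)\Psi_l.\label{tele}
\end{align}
We evaluate the seminorm $\Phi\mapsto\mu^\Phi(E)^{1/2}$ on each term.

The paths in $\calK$ are affected neither by the cutoffs nor by the killing. Hence $\mu^{\Psi_{l_*}}(E)\ge\nu_{l_*}(E)\ge\Q(\calK)$. By Lemma \ref{comp}, the last sum in \eqref{tele} has seminorm at most $C\vartheta^2$.

Consider next $\Phi=(1-a_l(P))\Psi_l$. By \eqref{excess}, up to a mass $C\vartheta^9$, the measure $\mu^\Phi$ is carried by points $\Gamma_{t_l}(Y')$ with $Y'\in\calS$ and $|\dot Y'(t_l)-\bar v(t_l)|\ge r$. Suppose that a curve of Lemma \ref{curves} leads from $\pi\Gamma_{t_l}(Y')$ to $\pi\Gamma_T(Y)$ in time $T-t_l$, for some $Y\in\calK$. Its concatenation with $Y'|_{[0,t_l]}$ satisfies the hypotheses of Lemma \ref{paths}(ii), so it is equal to $Y$. For $l\ge1$ this gives $\dot Y'(t_l)=\dot Y(t_l)$, a contradiction. Therefore
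\[
\mu^{U_{T-t_l}\Phi}(E)\le C\vartheta^9,\qquad l\ge1.
\]
In the same way, a curve starting with $\ell=0$ outside $B(\bar x(0),r)$ cannot reach $\pi(E)$. So the second term of \eqref{tele} has seminorm zero.

The term $l=0$ requires a separate argument, since at time zero no path has been recorded yet. Let $\Phi=(1-a_0(P))\Psi_0$. This state is deterministic. By compactness of $\calK$, the velocities in the support of its Wigner measure are at distance at least $10d$ from $\dot Y(0)$, for some $d>0$ and all $Y\in\calK$. By a fixed partition of unity in phase space, we write $\Phi$ as a finite sum of deterministic states $\Phi'$, up to an error tending to zero in norm. We choose the partition so fine that Steps 2 to 4 apply to each $\Phi'$ on a short time interval, with a straight reference path of velocity $v'$, a radius $r'\le d$, and initial cutoffs equal to one on the support of its Wigner measure. When $n=2$, we first discard a part of $\Phi$ near $\{x^1=x^2\}$, whose norm is arbitrarily small. Lemma \ref{comp} and \eqref{excess}, used for one step of small dyadic length $\vartheta'$, show the following. Up to a mass $C\vartheta'^6$, the measure $\mu^{U_{\vartheta'}\Phi'}$ is carried by points $\Gamma_{\vartheta'}(Y')$ with $|\dot Y'(0)-v'|\le2d$. Such a path $Y'$ is not an initial segment of a path in $\calK$. By Lemmas \ref{curves} and \ref{paths}(ii) again, $\mu^{U_T\Phi'}(E)\le C\vartheta'^6$. Letting $\vartheta'\to0$, we conclude that $\mu^{U_T\Phi}(E)=0$.

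Let $\mu=\mu^{U_T\psi^0}$. The triangle inequality in \eqref{tele} now yields
\[
\mu(E)^{1/2}\ge\Q(\calK)^{1/2}-C\vartheta^{7/2}-C\vartheta^2.
\]
Letting $\vartheta\to0$, we get $\mu(\Gamma_T\calK)\ge\Q(\calK)$. Countably many sets $\mathcal G(\bar x)$ cover $\calS$, and $\Gamma_T$ is injective on $\calS$. By inner regularity and Lemma \ref{paths}(i), it follows that $\mu\ge(\Gamma_T)_\#\Q$. Since $\mu$ has mass at most one,
\[
\mu^{U_T\psi^0}=(\Gamma_T)_\#\Q.
\]
Taking $\chi=0$ proves the proposition for the potential $\zeta V$, at time $T$ and likewise at all earlier times.

It remains to remove $\zeta$. Let $\zeta_2\in C_c^\infty(\calB^n)$ equal one near all positions that the limit process can reach before time $T$. We have just shown that the mass of $U_t\psi^0$ away from these positions tends to zero in mean. Moreover $\||P|^2U_t\psi^0\|\le C+C\sup|\zeta V|$. By interpolation and dominated convergence,
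\[
\int_0^T\E\big\|h^{-1}[|P|^2,\zeta_2]U_t\psi^0\big\|^2dt\to0.
\]
Duhamel's formula for $\zeta_2U_t\psi^0$ then gives $\E\|\psi_h(T)-U_T\psi^0\|^2\to0$. This proves Proposition \ref{main}, and Theorem \ref{th1} is the case $n=1$.
\end{proof}

\section{Proof of Theorem \ref{th2}}\label{pf2}

We may assume that $a$ is real. The function $\psi_h(t)\otimes\psi_h(t)$ solves the Schr\"odinger equation for two copies of the particle, and its initial Wigner measure is $\mu_0\otimes\mu_0$. This measure does not charge $\{x^1=x^2\}$, because the position marginal of $\mu_0$ has no atoms. The two components of the limit process are independent. Proposition \ref{main}, with $n=2$ and the symbol $a\otimes a$, gives
\[
\E\big[\langle\psi_h(t),\Op(a)\psi_h(t)\rangle^2\big]\to\Big(\int a\,df_t\Big)^2.
\]
Together with Theorem \ref{th1}, this proves the convergence in mean square. \qed

\end{document}
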